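\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Grig}{\mathfrak{G}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Rat}{Rat}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[The Atiyah problem for branch groups]
{The Atiyah problem for the Grigorchuk group\\ and other branch groups}
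\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\it Atiyah Problem} for a group $G$ concerns the von Neumann dimensions of the kernels of matrices over $\Z G$. For the first Grigorchuk group $\Grig$, the Strong Atiyah Conjecture predicts that they are dyadic rationals. We prove that they include every nonnegative real number whose binary digits can be computed in sublinear space, in particular $\pi$ and all nonnegative algebraic numbers. Irrational values therefore occur for a residually finite torsion group of intermediate growth, and Grabowski's question whether they force a lamplighter subgroup has a negative answer. More generally, we obtain transcendental values for every finitely generated regular branch group which is not virtually torsion-free. We also show that no algorithm recognizes the zero divisors of $\Z\Grig$. The proofs follow an idea of Ara and Goodearl, who realized rational series as diagonal operators over the lamplighter group by inverting polynomials in a truncated shift. A torsion group contains no shift, and we use instead a matrix having a copy of itself as a Schur complement.
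\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Atiyah Problem}
A $k\times l$ matrix $Y$ over the integral group ring of a countable group $\Gamma$ defines an operator $\ell^2(\Gamma)^l\to\ell^2(\Gamma)^k$. We write $\nul Y$ for the von Neumann dimension of its kernel, and $\B(\Gamma)$ for the set of all the numbers obtained in this way. When $\Gamma$ is finitely generated, these are the $L^2$-Betti numbers of the normal coverings of finite complexes with deck group $\Gamma$ (see \cite[Chapter 10]{Luck}). Atiyah \cite{Atiyah} asked whether such numbers can be irrational, and the study of $\B(\Gamma)$ is known as the \emph{Atiyah Problem} for $\Gamma$. The classical prediction is the following.

\medskip
{\bf Strong Atiyah Conjecture}: $\B(\Gamma)$ is contained in the additive group generated by the numbers $1/|H|$, where $H$ runs over the finite subgroups of $\Gamma$.
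\medskip

Linnell \cite{Linnell} proved this for a class of groups that includes all elementary amenable groups with a bound on the orders of their finite subgroups, and hence all groups of polynomial growth. It fails for the lamplighter group $\Z_2\wr\Z$ (\cite{GZ}, \cite{GLSZ}). Dicks and Schick \cite{DS} found a candidate for an irrational value, and Austin \cite{Austin} proved that irrational values exist. Explicit ones were then given in \cite{GrabT}, \cite{PSZ} and \cite{LW}, and for the groups $\Z_p\wr\Z$ themselves in \cite{GrabI} and \cite{AC}. (The $L^2$-Betti numbers of a group, for which there are flexible realization theorems such as those of \cite{FFS}, are a different matter, because classifying spaces need not have finite type.)

\subsection{Lamplighter groups and branch groups}
Grabowski pointed out in the introduction to \cite{GrabI} that all the groups known to give irrational values contain a lamplighter group $\Z_p\wr\Z$. He asked whether $\B(\Gamma)\not\subseteq\Q$ forces $\Gamma$ to contain one, and he described this problem as the limit of the available methods. A group with a lamplighter subgroup has exponential growth and has elements of infinite order. We know of no earlier irrational value for a group of subexponential growth, or for a torsion group.

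The basic test case for both classes is the first Grigorchuk group $\Grig$, a finitely generated, residually finite $2$-group of intermediate growth (\cite{Grig}, \cite[Chapter VIII]{Harpe}). Here the Strong Atiyah Conjecture says that $\B(\Grig)\subseteq\Z[\frac12]$, and as far as we are aware this had not been decided either. The group $\Grig$ is a regular branch group, as are the Gupta--Sidki $p$-groups \cite{GS}. We refer to \cite{BGS} for a survey of this class. What matters for us is that these groups have a finitely generated subgroup $K$ containing a copy of $K\times K$.

\subsection{Values over branch groups}
Let $G$ be a finitely generated regular branch group which is not virtually torsion-free. We prove three results. (I) The set $\B(G)$ contains transcendental numbers (Theorem \ref{thm:dioph} and Corollary \ref{cor:transc}). (II) There is no algorithm deciding whether an element of $\Z G$ has nonzero kernel on $\ell^2(G)$. For $G=\Grig$, this means that being a zero divisor is undecidable (Corollary \ref{cor:undec}). (III) The set $\B(\Grig)$ contains every nonnegative real number whose $n$-th binary digit can be computed in space $o(n)$ (Theorem \ref{thm:digits}). For instance, it contains $1/3$, $\sqrt2$ and $\pi$.

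Thus the Strong Atiyah Conjecture is false for $\Grig$ and for the Gupta--Sidki groups, and rationality does not extend from polynomial to subexponential growth. Grabowski's question is answered by groups which do not even have a lamplighter group as a subquotient. The closest predecessor of (II) is the undecidability of the zero divisor problem for $(\Z_2\wr\Z)^4$, proved in \cite{GrabV}. We do not obtain a complete description of $\B(\Grig)$. All our groups have arbitrarily large finite subgroups, so we say nothing about the conjecture for groups with bounded torsion.

\subsection{Connections with rational series}
Our starting point is the work of Ara and Goodearl \cite[Section 6]{AG}. They cut down the shift in $\Z_2\wr\Z$ by the averaging idempotent of one lamp. The resulting partial isometry $s$ is a direct sum of nilpotent blocks of all sizes, with geometrically decreasing weights. Inverting polynomials in $s$ and $s^*$, and compressing to the ends of the blocks, they obtain operators which act on the $n$-th block as the $n$-th coefficient of a given rational series. The rank of such an operator is a weighted count of the nonzero coefficients, and Cramer's rule carries it back to a matrix over the group algebra.

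We carry out this plan in a group $K$ which contains a direct product $\Phi\times\delta(K)$, where $\Phi$ is finite and $\delta$ is an injective endomorphism. The commuting subgroups $\Phi,\delta(\Phi),\delta^2(\Phi),\dots$ serve as lamps. However, if $K$ is a torsion group, none of its elements shifts them. The substitute is Theorem \ref{thm:fixed}. It provides a matrix $S$ over the group algebra of a power of $K$ such that $1-S$ reduces, by Schur complements, to $1-P\delta(S)$, for an idempotent $P$ supported on the first lamps. Inverting $1-S$ then solves a prescribed linear recursion in $\delta$, and so it reaches all the lamps at once.

Several other ideas are borrowed. The matrix $S$ is a linear analogue of the self-simulating automata and tile sets of G\'acs \cite{Gacs} and of Durand, Romashchenko and Shen \cite{DRS}. Lemma \ref{lem:monoid} turns sums into products by means of $3\times3$ elementary matrices, as Ben-Or and Cleve did for algebraic formulas \cite{BC}. Comparing the sizes of independent blocks goes back to \cite{DS} and \cite{GrabI}, and Turing machines were brought into the Atiyah Problem in \cite{GrabT}.

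\section{Background and preliminaries}\label{sect:prelims}

All groups are countable, and $\Z^+$ is the set of nonnegative integers. A system of \emph{matrix units} in a ring is a finite family of nonzero elements $e_{ab}$ such that $e_{ab}e_{cd}$ equals $e_{ad}$ if $b=c$ and $0$ otherwise. We do not require that $\sum_a e_{aa}=1$.

\subsection{Ranks and nullities}
Let $\U(\Gamma)$ be the algebra of operators affiliated to the von Neumann algebra of $\Gamma$, and let $\rk$ be its canonical rank function on matrices, normalized by $\rk(1)=1$. For a matrix $Y$ with $l$ columns, set $\nul Y:=l-\rk Y$. This agrees with the notation of the introduction. We use the following standard facts (see \cite[Chapters 6 and 8]{Luck}).
\begin{enumerate}
\item[(R1)] Only zero matrices have rank $0$. A square matrix is invertible if and only if its nullity is $0$.
\item[(R2)] An injective homomorphism $\Gamma\to\Gamma'$ extends to a rank-preserving embedding $\U(\Gamma)\to\U(\Gamma')$. In particular, $\B(\Gamma)\subseteq\B(\Gamma')$.
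\item[(R3)] The subalgebras $\U(\Gamma_1)$ and $\U(\Gamma_2)$ of $\U(\Gamma_1\times\Gamma_2)$ commute. If $h\in\Q\Gamma_1$ is an idempotent and $Y$ is a matrix over $\U(\Gamma_2)$, then $\rk(hY)=\rk(h)\rk(Y)$.
\end{enumerate}
Let $(h_n)$ be a countable family of orthogonal idempotents with $\sum_n\rk h_n=1$, all commuting with the entries of $Y$. Then
\begin{equation}\label{eq:blocks}
\rk Y=\sum_n\rk(h_nY).
\end{equation}
Indeed, $\rk Y=\rk(hY)+\rk((1-h)Y)$ for each finite sum $h$ of the $h_n$, and the last term can be made arbitrarily small.

Suppose that $Y=\left(\begin{smallmatrix}Y_{11}&Y_{12}\\Y_{21}&Y_{22}\end{smallmatrix}\right)$ with $Y_{22}$ invertible. Row and column operations show that $Y$ has the same nullity as the \emph{Schur complement} $Y_{11}-Y_{12}Y_{22}^{-1}Y_{21}$. If $Y$ is invertible, the inverse of the Schur complement is the upper left block of $Y^{-1}$. Taking the two Schur complements of $\left(\begin{smallmatrix}1&x\\y&1\end{smallmatrix}\right)$, we get
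\begin{equation}\label{eq:xy}
\nul(1-xy)=\nul(1-yx)
\end{equation}
for rectangular matrices $x$, $y$. When this number is $0$, we also have $y(1-xy)^{-1}=(1-yx)^{-1}y$.

\subsection{The rational closure}
Let $\Rat(\Gamma)$ be the set of elements $cA^{-1}b$ of $\U(\Gamma)$, where $c$, $A$, $b$ are a row, a square matrix and a column over $\Q\Gamma$, and $A$ is invertible over $\U(\Gamma)$. This is a subalgebra containing $\Q\Gamma$, because
\begin{equation}\label{eq:sumprod}
\begin{aligned}
cA^{-1}b+c'A'^{-1}b'&=\begin{pmatrix}c&c'\end{pmatrix}\begin{pmatrix}A&0\\0&A'\end{pmatrix}^{-1}\begin{pmatrix}b\\b'\end{pmatrix},\\
cA^{-1}b\,c'A'^{-1}b'&=\begin{pmatrix}c&0\end{pmatrix}\begin{pmatrix}A&-bc'\\0&A'\end{pmatrix}^{-1}\begin{pmatrix}0\\b'\end{pmatrix}.
\end{aligned}
\end{equation}
By the first formula, any matrix $Y$ over $\Rat(\Gamma)$ can be written as $cA^{-1}b$ with $b$ and $c$ rectangular. Then $-Y$ is a Schur complement of the matrix $\left(\begin{smallmatrix}0&c\\b&A\end{smallmatrix}\right)$ over $\Q\Gamma$. It follows that $\Rat(\Gamma)$ contains the inverse of each of its elements which is invertible in $\U(\Gamma)$. Clearing denominators, we also obtain
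\begin{equation}\label{eq:cramer}
\nul Y=\nul\begin{pmatrix}0&c\\b&A\end{pmatrix}\in\B(\Gamma).
\end{equation}
This is the form of Cramer's rule that we need (cf.\ \cite[Section 7.1]{Cohn}).

\subsection{Admissible triples}
We call $(K,\Phi,\delta)$ an \emph{admissible triple} if $K$ is a finitely generated group, $\Phi$ is a finite subgroup, $\delta$ is an endomorphism of $K$, and
\begin{enumerate}
\item $(\varphi,g)\mapsto\varphi\,\delta(g)$ is an injective homomorphism $\Phi\times K\to K$;
\item $\Q\Phi$ contains a system of $3\times3$ matrix units.
\end{enumerate}

\begin{lemma}\label{lem:triple}
Let $K$ be a finitely generated group containing a copy of $K\times K$, and let $F$ be a nonabelian finite subgroup of $K$. For each $s\ge4$ there is an admissible triple $(K,\Phi,\delta)$ with $\Phi\cong F^s$. Moreover, $\Q[F^{2j}]$ contains $2^j\times2^j$ matrix units for all $j\ge1$.
\end{lemma}

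\begin{proof}
All finite direct powers of $K$ embed in $K$, and hence so does $F^s\times K$. This gives $\Phi$ and $\delta$ satisfying (1). The diagonal of $F^2$ is not a normal subgroup, so its averaging idempotent is not central. Thus the semisimple algebra $\Q[F^2]$ is not a product of division rings, and it contains $2\times2$ matrix units. Tensor powers yield the last statement, and with it (2).
\end{proof}

\subsection{Regular branch groups}
Let $G$ be a group of automorphisms of a regular rooted tree. For an automorphism $x$ and a vertex $v$, let $x_v$ be the automorphism which acts as $x$ on the subtree below $v$ and trivially elsewhere. If $G$ is a \emph{regular branch group}, it has a subgroup $K$ of finite index such that $x_v\in K$ for all $x\in K$ and all $v$. This is the only part of the definition that we use. The group $\Grig$ and the Gupta--Sidki groups are infinite, finitely generated, torsion, regular branch groups \cite{BGS}.

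\begin{lemma}\label{lem:branch}
Let $G$ be a finitely generated regular branch group which is not virtually torsion-free, and let $K$ be as above. Then $K$ is finitely generated, and it contains copies of $K\times K$ and of $\Z_p\wr\Z_p$ for some prime $p$. For $G=\Grig$, it contains the dihedral group $D_8=\Z_2\wr\Z_2$.
\end{lemma}

\begin{proof}
The subgroup $K$ is finitely generated because it has finite index. If $v\ne w$ are vertices of the first level, then $(x,y)\mapsto x_vy_w$ embeds $K\times K$ in $K$. Choose $x\in K$ of prime order $p$ and a vertex $v$ moved by $x$. The $p$ conjugates of $x_v$ under $\langle x\rangle$ have disjoint supports, so $\langle x,x_v\rangle\cong\Z_p\wr\Z_p$. In $\Grig$ we must have $p=2$.
\end{proof}

\section{A finite alphabet stable under $\delta$}\label{sect:alphabet}

In this section and the next, we fix an admissible triple $(K,\Phi,\delta)$ and matrix units $e_{ij}\in\Q\Phi$, for $i,j\in\{0,1,2\}$. Set $p:=e_{00}$. We let $\delta$ act coordinatewise on the direct powers of $K$, and we keep the same name for its extensions to their group algebras and algebras of affiliated operators. Note that $\Q[\Phi^n]$ commutes with $\delta(\U(K^n))$.

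Our aim here is to find finitely many operators, three of which are arbitrary matrices of arbitrary size, such that the image of each under $\delta$ is given by a word in these operators, up to an idempotent factor. It is essential that the words do not depend on the three matrices, or on their size.

Choose a positive integer $n_0$ such that the ring $A:=\Z[1/n_0][K]$ contains the $e_{ij}$. This is a finitely generated ring, and $\delta(A)\subseteq A$. We identify $A\otimes A$ with $\Z[1/n_0][K^2]$.

\begin{lemma}\label{lem:monoid}
There is a finite set $\Omega_0\subseteq A\otimes A$, containing $p\otimes p$, such that $(p\otimes p)\delta(x)$ is a product of elements of $\Omega_0$ for every $x\in A\otimes A$.
\end{lemma}

\begin{proof}
Put $e:=\sum_ie_{ii}$ and $w:=\sum_{i,j}e_{ij}\otimes e_{ji}$, so that
\[
w^2=e\otimes e\qquad\text{and}\qquad w(1\otimes e_{ij})w=e_{ij}\otimes e .
\]
Let $\Omega_0$ consist of $p\otimes p$, $e_{10}\otimes1$, $w$, and the elements $1\pm e_{ij}\otimes a$ and $1\pm a\otimes e_{ij}$, where $i\ne j$ and $a$ runs over a finite set of ring generators of $A$ that includes $1$. Let $\mathcal S$ be the multiplicative semigroup generated by $\Omega_0$.

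Consider the following three families, indexed by $i\ne j$:
\begin{gather*}
u_{ij}(x)=1+e_{ij}\otimes x\quad(x\in A),\qquad\qquad u_{ij}(x)=1+x\otimes e_{ij}\quad(x\in A),\\
u_{ij}(x)=e\otimes e+(e_{ij}\otimes e)\delta(x)\quad(x\in A\otimes A).
\end{gather*}
In each case the coefficient commutes with the matrix units. Hence, for distinct $i,j,k$, we have the usual relations between elementary matrices:
\[
u_{ij}(x)u_{ij}(y)=u_{ij}(x+y),\qquad u_{ik}(x)u_{kj}(y)u_{ik}(-x)u_{kj}(-y)=u_{ij}(xy).
\]
Therefore the set of those $x$ such that $u_{ij}(\pm x)\in\mathcal S$ for all $i\ne j$ is closed under negatives, sums and products. For the first two families, this set contains the generators of $A$, and so it equals $A$. For the third family and $a\in A$, we then have
\[
u_{ij}(1\otimes a)=w^2\bigl(1+e_{ij}\otimes\delta(a)\bigr)\in\mathcal S,\qquad
u_{ij}(a\otimes1)=w\bigl(1+\delta(a)\otimes e_{ij}\bigr)w\in\mathcal S,
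\]
using that $w$ commutes with $\delta(a)\otimes1$. Thus the whole third family lies in $\mathcal S$. Finally, $(p\otimes p)\,u_{01}(x)\,(e_{10}\otimes1)=(p\otimes p)\delta(x)$.
\end{proof}

For $r\ge1$, consider the group
\[
L_r:=K\times K^r\times K^r\times K^r .
\]
We call the first factor the \emph{data factor}, and the other three the \emph{tapes} $1,2,3$, numbered modulo $3$. For $x\in\Q[K^r]$, let $x^{(i)}\in\Q L_r$ be the copy of $x$ on tape $i$.

The tensor products of $r$ of the $e_{ij}$ form matrix units $E_{ab}\in\Q[\Phi^r]$, for $0\le a,b<3^r$, which we number so that $E_{00}=p^{\otimes r}$. Let $\M_r\cong M_{3^r}(\Q)$ be their span, and set
\[
p_i:=E_{00}^{(i)},\qquad P:=p_1p_2p_3,\qquad \tau:=\rk P=(\rk p)^{3r}.
\]
The number $\tau$ is rational, and $0<\tau<1$. The idempotents $p_i$ commute with the data factor and with $\delta(\U(L_r))$. Applying (R2) and (R3) to the subgroup $\Phi^{3r}\times\delta(L_r)$ of $L_r$, we obtain
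\begin{equation}\label{eq:scale}
\rk\bigl(P\delta(Y)\bigr)=\tau\rk Y
\end{equation}
for all matrices $Y$ over $\U(L_r)$.

Given $\omega\in\Q[K^2]$ and $1\le t\le r$, we may place a copy of $\omega$ on the $t$-th coordinates of the tapes $i+1$ and $i+2$, in this order. Let $\omega^{[i]}\in\Q L_r$ be the product of these $r$ commuting copies. The map $\omega\mapsto\omega^{[i]}$ commutes with $\delta$ and is multiplicative, and $(p\otimes p)^{[i]}=p_{i+1}p_{i+2}$. It is not additive, which is why Lemma \ref{lem:monoid} had to avoid sums.

\begin{construction}\label{con:alphabet}
Set
\[
\alpha:=\sum_je_{0j}\,\delta(e_{j0}),\qquad\beta:=\sum_je_{j0}\,\delta(e_{0j}),
\]
and let $\Omega\subseteq A\otimes A$ be obtained by adjoining to $\Omega_0$ the four elements
\[
\alpha\otimes1,\qquad\beta\otimes1,\qquad\sum_je_{j0}\otimes e_{0j},\qquad\sum_je_{0j}\otimes e_{j0}.
\]
We define a finite alphabet $\Lambda=\Lambda_1\sqcup\Lambda_2\sqcup\Lambda_3$. The set $\Lambda_i$ contains a letter $[\omega]_i$ for each $\omega\in\Omega$, and three letters $b^{i+1}_1,b^{i+1}_2,b^{i+1}_3$. In addition, $\Lambda_1$ contains a finite symmetric generating set of $K$, whose members we call \emph{data letters}.

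Any choice of $r\ge1$ and of $B_1,B_2,B_3\in\M_r$ determines an algebra homomorphism $\rho\colon\Q\langle\Lambda\rangle\to\Q L_r$ such that
\[
\rho([\omega]_i)=\omega^{[i]},\qquad\rho(b^i_\nu)=B_\nu^{(i)},
\]
and such that each data letter goes to the corresponding element of the data factor. We call $\rho$ an \emph{evaluation}.
\end{construction}

Observe that $\rho(\Lambda_i)$ commutes with everything on tape $i$. Also, for $i\ne j$, one of the last two elements adjoined to $\Omega_0$ provides a letter $h_{ji}$ such that
\begin{equation}\label{eq:handover}
\rho(h_{ji})=\sum_aE_{a0}^{(j)}E_{0a}^{(i)}
\end{equation}
for all evaluations $\rho$.

\begin{proposition}\label{prop:subst}
For each $\lambda\in\Lambda_i$ there is a word $\sigma(\lambda)$ in the alphabet $\Lambda_i$ such that
\[
\rho(\sigma(\lambda))=p_{i+1}p_{i+2}\,\delta(\rho(\lambda))
\]
for all evaluations $\rho$.
\end{proposition}

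\begin{proof}
If $\lambda=[\omega]_i$, write $(p\otimes p)\delta(\omega)=\omega_1\cdots\omega_k$ as in Lemma \ref{lem:monoid}, and take $\sigma(\lambda):=[\omega_1]_i\cdots[\omega_k]_i$. If $\lambda$ is a data letter, take $[p\otimes p]_1$ followed by a word in the data letters that represents $\delta(\lambda)$.

For the remaining letters, note that $\alpha^{\otimes r}=\sum_aE_{0a}\delta(E_{a0})$ and $\beta^{\otimes r}=\sum_bE_{b0}\delta(E_{0b})$. Since $\M_r$ commutes with $\delta(\M_r)$, we get
\[
\alpha^{\otimes r}E_{ab}\,\beta^{\otimes r}=E_{0a}E_{ab}E_{b0}\,\delta(E_{a0}E_{0b})=E_{00}\,\delta(E_{ab}).
\]
By linearity, $\alpha^{\otimes r}B\beta^{\otimes r}=E_{00}\delta(B)$ for every $B\in\M_r$. Hence we may take
\[
\sigma(b^{i+1}_\nu):=[p\otimes p]_i\,[\alpha\otimes1]_i\;b^{i+1}_\nu\,[\beta\otimes1]_i .\qedhere
\]
\end{proof}

Three matrices are enough to store any finite list of matrices. For $q\le3^r$, we identify $M_q(\Q)$ with the span of the $E_{ab}$ with $a,b<q$.

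\begin{lemma}\label{lem:store}
Let $T_0,\dots,T_{n-1}\in M_q(\Q)$, and assume that $3^r\ge nq$. Then there are $B_1,B_2,B_3\in\M_r$ such that $B_1B_2^kB_3=T_k$ for $0\le k<n$.
\end{lemma}

\begin{proof}
Split the first $nq$ coordinates of $\Q^{3^r}$ into consecutive copies $V_0,\dots,V_{n-1}$ of $\Q^q$. Let $B_3$ be the coordinate projection onto $V_0$, let $B_2$ map $V_k$ identically onto $V_{k+1}$ for $k<n-1$, and let $B_1$ map $V_k$ to $V_0$ by $T_k$.
\end{proof}

\section{A matrix containing a copy of itself}\label{sect:fixed}

Fix $d\ge1$. We first write down a $3\times3$ matrix over the free algebra $\Q\langle\Lambda\rangle$ which, under a suitable evaluation, behaves like the transition matrix of any given labelled graph. The current vertex is stored on one tape while the labels act on the other factors. We then apply this to a graph which describes the image of that same matrix under $\delta$.

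\begin{definition}
A \emph{program} is a finite directed graph, with vertex set $\V$, together with the following data.
\begin{enumerate}
\item Each vertex $a$ has a \emph{mode} $i(a)\in\{1,2,3\}$.
\item Each edge $a\to b$ has a weight in $\Q$ and a label. The label is either the pair $(i(b),i(a))$, in which case the edge is called a \emph{switch}, or a letter of $\Lambda_{i(a)}$, in which case we require that $i(b)=i(a)$.
\item There are distinct marked vertices $a_0,a_1,\dots,a_d$ of mode $1$.
\end{enumerate}
Given an evaluation $\rho$, the \emph{value} of an edge $a\to b$ of weight $t$ is $t\,p_{i(b)}\,g\,p_{i(a)}$, where $g=1$ for a switch and $g=\rho(\lambda)$ for an edge labelled by a letter $\lambda$. The value of a path is the product of the values of its edges, with later edges on the left. The \emph{transition matrix} is the $\V\times\V$ matrix $N$ over $\Q L_r$ whose entry $N_{ba}$ is the sum of the values of the edges $a\to b$.
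\end{definition}

Let $\mathcal T:=\Lambda\sqcup\{1,2,3\}^2\sqcup\{0,\dots,d\}$, and choose a bijection $\theta\mapsto\bar\theta$ from $\mathcal T$ onto $\{0,\dots,|\mathcal T|-1\}$. Define words
\[
t^i_\theta:=b^i_1\,(b^i_2)^{\bar\theta}\,b^i_3\qquad(\theta\in\mathcal T,\ i=1,2,3),
\]
and define $\mathbf S\in M_3(\Q\langle\Lambda\rangle)$ by
\begin{equation}\label{eq:formalS}
\mathbf S_{ii}:=t^i_{(i,i)}+\sum_{\lambda\in\Lambda_i}t^i_\lambda\,\lambda,\qquad\qquad\mathbf S_{ji}:=h_{ji}\,t^i_{(j,i)}\quad(j\ne i).
\end{equation}
No program and no value of $r$ is involved in this definition.

\begin{proposition}\label{prop:universal}
For every program there are an evaluation $\rho$, a $3\times\V$ matrix $J$ and a $\V\times3$ matrix $J'$ over $\Q L_r$ with the following properties:
\begin{enumerate}
\item[(a)] $\rho(\mathbf S)=JNJ'$, and $J'J$ is the diagonal matrix with entries $p_{i(a)}$. In particular, $J'JN=N$.
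\item[(b)] The column of $J$ indexed by $a_0$ is $(\rho(t^1_0),0,0)^T$, and the row of $J'$ indexed by $a_l$ is $(\rho(t^1_l),0,0)$ for $1\le l\le d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $\V$ with $\{1,\dots,q-1\}$, and choose $r$ with $3^r\ge q|\mathcal T|$. For $\theta\in\Lambda\sqcup\{1,2,3\}^2$, let $T_\theta$ be the sum of the matrices $tE_{ba}$ over the edges $a\to b$ with label $\theta$, where $t$ is the weight of the edge. For the remaining elements of $\mathcal T$, put $T_0:=E_{a_00}$ and $T_l:=E_{0a_l}$ for $1\le l\le d$. By Lemma \ref{lem:store}, there is an evaluation $\rho$ such that $\rho(t^i_\theta)=T_\theta^{(i)}$ for all $i$ and $\theta$.

Set $J_{ia}:=E_{a0}^{(i)}$ and $J'_{ai}:=E_{0a}^{(i)}$ when $i=i(a)$, and let all the other entries be $0$. The description of $J'J$ and part (b) are then immediate. An edge $a\to b$ of weight $t$, with $i(a)=i$ and $i(b)=j$, contributes
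\[
t\,E_{b0}^{(j)}\,g\,E_{0a}^{(i)}
\]
to the $(j,i)$ entry of $JNJ'$. If its label is a letter $\lambda$, then $j=i$ and $g=\rho(\lambda)$ commutes with tape $i$, so the contribution is $tE_{ba}^{(i)}\rho(\lambda)$. For a switch with $j=i$, it is $tE^{(i)}_{ba}$. For a switch with $j\ne i$, it is $t\rho(h_{ji})E_{ba}^{(i)}$, by \eqref{eq:handover}. Summing over the edges and comparing with \eqref{eq:formalS}, we find that $JNJ'=\rho(\mathbf S)$.
\end{proof}

In the rest of this section, $\Q K$ means the group algebra of the data factor.

\begin{lemma}\label{lem:paths}
Let $y\in\Q K$ and $z\in\Q\langle\Lambda\rangle$. Two given vertices of mode $1$, possibly equal, can be joined by finitely many paths, with new and pairwise distinct interior vertices, in such a way that for every evaluation $\rho$ the values of these paths add up to $Py\,\delta(\rho(z))$.
\end{lemma}

\begin{proof}
To a word $w=\lambda_k\cdots\lambda_1$ in $\Lambda_i$ we associate a path with all weights $1$. It consists of a switch from mode $1$ to mode $i$, then edges labelled $\lambda_1,\dots,\lambda_k$, and then a switch back to mode $1$. Since $p_i$ commutes with $\rho(\Lambda_i)$, its value is $p_1p_i\rho(w)p_1$. For $w=\sigma(\lambda)$ this equals $P\delta(\rho(\lambda))$, by Proposition \ref{prop:subst}. If $w$ is $[p\otimes p]_1$ followed by a word in the data letters representing $g\in K$, the value is $Pg$.

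Recall that the idempotent $P$ commutes with $\Q K$ and with the image of $\delta$. By concatenating paths of these two kinds and changing one weight, we therefore obtain a path of value $tPg\,\delta(\rho(w'))$, for any $t\in\Q$, any $g\in K$ and any word $w'$ in $\Lambda$. The lemma follows by expanding $y$ and $z$.
\end{proof}

We can now prove the result on which the remainder of the paper rests.

\begin{theorem}\label{thm:fixed}
Let $(K,\Phi,\delta)$ be an admissible triple, let $M\in M_d(\Q K)$, and let $V\in(\Q K)^d$ be a column. Then there exist $r\ge1$ and a column $X\in\Rat(L_r)^d$ such that
\[
X=PV+PM\,\delta(X).
\]
\end{theorem}

\begin{proof}
Start with a set $\V_0$ of $d+4$ vertices of mode $1$, listed as $a_0$; $c_1,c_2,c_3$; $a_1,\dots,a_d$. Using Lemma \ref{lem:paths}, attach paths whose total values, for every evaluation $\rho$, are as follows:
\begin{align*}
a_0\to c_1&:\ \ P\delta(\rho(t^1_0)), &
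c_i\to c_j&:\ \ P\delta(\rho(\mathbf S_{ji})),\\
a_0\to a_k&:\ \ PV_k, &
c_1\to a_k&:\ \ \sum_{l=1}^dPM_{kl}\,\delta(\rho(t^1_l)).
\end{align*}
Here $1\le i,j\le3$ and $1\le k\le d$. The result is a program, and it has been built without choosing an evaluation. We may therefore apply Proposition \ref{prop:universal} to it, which fixes $r$, $\rho$, $J$ and $J'$. Put $S:=\rho(\mathbf S)$. Let $u$ be the column of $J$ indexed by $a_0$, and let $v$ be the $d\times3$ matrix formed by the rows of $J'$ indexed by $a_1,\dots,a_d$.

The vertices outside $\V_0$ span a disjoint union of directed paths, so the corresponding diagonal block of $N$ is nilpotent. Hence the same block of $1-N$ is invertible, and its inverse is a finite geometric series. The Schur complement of this block is $1-N_0$, where each entry of $N_0$ is the total value of the paths attached between the corresponding vertices of $\V_0$. By Proposition \ref{prop:universal}(b),
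\[
N_0=\begin{pmatrix}0&0&0\\ P\delta(u)&P\delta(S)&0\\ PV&PM\delta(v)&0\end{pmatrix},
\]
with diagonal blocks of sizes $1$, $3$, $d$. Applying \eqref{eq:xy} with $x=JN$ and $y=J'$, we obtain
\[
\nul(1-S)=\nul(1-N)=\nul(1-N_0)=\nul\bigl(1-P\delta(S)\bigr).
\]
On the other hand, $1-P\delta(S)=(1-P)I_3+P\delta(1-S)$. By \eqref{eq:scale}, this matrix has rank $3(1-\tau)+\tau\rk(1-S)$, and so its nullity is $\tau\nul(1-S)$. Since $\tau<1$, all the nullities above are $0$. Thus the four matrices are invertible over $\U(L_r)$, and
\[
\bigl(1-P\delta(S)\bigr)^{-1}=(1-P)I_3+P\delta\bigl((1-S)^{-1}\bigr).
\]

Set $X:=v(1-S)^{-1}u\in\Rat(L_r)^d$. The lower left $d\times1$ block of $(1-N_0)^{-1}$ is
\begin{equation}\label{eq:corner}
PV+PM\delta(v)\bigl(1-P\delta(S)\bigr)^{-1}P\delta(u)=PV+PM\delta(X).
\end{equation}
This is also the part of $(1-N)^{-1}$ lying in the rows $a_1,\dots,a_d$ and the column $a_0$. Now
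\[
J'(1-S)^{-1}J=(1-N)^{-1}J'J .
\]
In the indicated rows and column, the left side is $X$, while the right side is \eqref{eq:corner} multiplied on the right by $p_1$. Since $p_1$ commutes with the entries of $V$, $M$ and $\delta(X)$, and $Pp_1=P$, the proof is complete.
\end{proof}

\section{Transcendental values and zero divisors}\label{sect:transc}

Set $P_0:=1$ and $P_n:=P\,\delta(P)\cdots\delta^{n-1}(P)$ for $n\ge1$. These form a decreasing sequence of idempotents in $\Q L_r$, and $P_n$ commutes with $\delta^n(\U(L_r))$. By \eqref{eq:scale}, $\rk P_n=\tau^n$. They play the part of the projections $s^n(s^*)^n$ in \cite{AG}. The simplest case of Theorem \ref{thm:fixed} gives an operator which reads off the index $n$.

\begin{proposition}\label{prop:counter}
For every admissible triple there exist $r\ge1$, an element $X\in\Rat(L_r)$, and orthogonal idempotents $h_n\in\Q L_r$ such that
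\[
Xh_n=h_nX=nh_n\qquad\text{and}\qquad\rk h_n=(1-\tau)\tau^n\qquad(n\in\Z^+).
\]
\end{proposition}

\begin{proof}
Take $d=1$ and $M=V=1$ in Theorem \ref{thm:fixed}, so that $X=P+P\delta(X)$, and put $h_n:=P_n-P_{n+1}$. Iterating, we get
\[
X=P_1+\cdots+P_{n+1}+P_{n+1}\,\delta^{n+1}(X).
\]
The idempotent $h_n$ commutes with all the terms. Moreover, $P_jh_n=h_n$ for $j\le n$, and $P_{n+1}h_n=0$.
\end{proof}

In one variable, the Skolem--Mahler--Lech Theorem makes the zero set of a rational series eventually periodic, which is the reason why the ranks computed in \cite{AG} are rational. With several independent copies of $X$, there is no such restriction.

\begin{theorem}\label{thm:dioph}
Let $K$ be a finitely generated group which contains a copy of $K\times K$ and a nonabelian finite subgroup. There is a rational number $\tau$, with $0<\tau<1$, such that
\[
(1-\tau)^k\sum_{\substack{n_1,\dots,n_k\in\Z^+\\ f(n_1,\dots,n_k)=0}}\tau^{n_1+\cdots+n_k}\ \in\ \B(K)
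\]
for every $k\ge1$ and every polynomial $f\in\Z[t_1,\dots,t_k]$.
\end{theorem}

\begin{proof}
Choose an admissible triple by Lemma \ref{lem:triple}, and let $r$, $X$ and $h_n$ be as in Proposition \ref{prop:counter}. Let $X_1,\dots,X_k\in\Rat(L_r^k)$ be the copies of $X$ on the $k$ factors. They commute by (R3), and we set $Y:=f(X_1,\dots,X_k)$. The idempotents $h_{n_1}\otimes\cdots\otimes h_{n_k}$ are orthogonal, and their ranks $(1-\tau)^k\tau^{n_1+\cdots+n_k}$ add up to $1$. The element $Y$ commutes with each of them and acts on it as the scalar $f(n_1,\dots,n_k)$. By \eqref{eq:blocks}, the displayed number is $\nul Y$. It belongs to $\B(L_r^k)$ by \eqref{eq:cramer}, and $L_r^k$ embeds in $K$.
\end{proof}

We use the following consequence of Nesterenko's work on modular functions, proved in \cite{DNNS}: if $\tau$ is algebraic and $0<|\tau|<1$, then $\sum_{n\ge0}\tau^{n^2}$ is transcendental.

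\begin{corollary}\label{cor:transc}
If a group $G$ has a subgroup $K$ as in Theorem {\rm\ref{thm:dioph}}, then $\B(G)$ contains a transcendental number. This holds for every finitely generated regular branch group which is not virtually torsion-free, and in particular for $\Grig$ and for the Gupta--Sidki groups.
\end{corollary}

\begin{proof}
The zeros of $f=t_1+t_2-t_2^2$ in $(\Z^+)^2$ are the pairs $(n^2-n,n)$ for $n\in\Z^+$. Hence $(1-\tau)^2\sum_{n\ge0}\tau^{n^2}\in\B(K)\subseteq\B(G)$. The second statement follows from Lemma \ref{lem:branch}.
\end{proof}

In the next result, an element of $\Z G$ is given as an integer combination of words in a fixed finite generating set.

\begin{corollary}\label{cor:undec}
Let $G$ be a finitely generated group with a subgroup $K$ as in Theorem {\rm\ref{thm:dioph}}. No algorithm decides, given $y\in\Z G$, whether $\nul y>0$. If $G$ is amenable, for instance if $G=\Grig$, then no algorithm decides whether $yz=0$ for some nonzero $z\in\Z G$.
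\end{corollary}

\begin{proof}
Fix once and for all an expression $cA^{-1}b$ for the element $X$ used above. Given $f\in\Z[t_1,\dots,t_k]$, formulas \eqref{eq:sumprod} and \eqref{eq:cramer} allow us to compute a square matrix $Z=(Z_{ab})$ over $\Q[L_r^k]$ with $\nul Z=\nul f(X_1,\dots,X_k)$. By Lemma \ref{lem:triple}, we can compute matrix units $\varepsilon_{ab}$ of the same size in some $\Q[F^{2j}]$, where $F\le K$ is finite and nonabelian. The element
\[
y:=\Bigl(1-\sum_a\varepsilon_{aa}\Bigr)\otimes1+\sum_{a,b}\varepsilon_{ab}\otimes Z_{ab}\ \in\ \Q[F^{2j}\times L_r^k]
\]
has nullity $\rk(\varepsilon_{11})\nul Z$. An embedding $F^{2j}\times L_r^k\to G$ can be computed on generators by iterating one fixed embedding $K\times K\to K$. After clearing denominators, we have computed an element of $\Z G$ whose nullity is positive exactly when $f$ has a zero in $(\Z^+)^k$. The latter property is undecidable, by the negative solution of Hilbert's tenth problem \cite{Mat}.

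If $G$ is amenable, then an element of $\mathbb CG$ which annihilates a nonzero vector of $\ell^2(G)$ annihilates a nonzero element of $\mathbb CG$ \cite{Elek}. For $y\in\Z G$, the equation $yz=0$ is a linear system with integer coefficients, so $z$ can then be taken in $\Z G$. This proves the second statement. The group $\Grig$ is amenable because it has subexponential growth.
\end{proof}

\section{Realizing prescribed numbers over the Grigorchuk group}\label{sect:digits}

Throughout this section, $K$ is a finitely generated group which contains copies of $K\times K$ and $D_8$. By Lemma \ref{lem:branch}, $\Grig$ has such a subgroup. We first extend the representation of rational series in \cite{AG} to noncommuting variables.

Let $\Theta$ be a finite alphabet. We identify a word in $\Theta\times\Theta$ with a pair $(a,b)$ of words in $\Theta$ of equal length. A function $\phi$ from such pairs to $\Q$ is a \emph{rational series} if $\phi(a,b)=\xi\,\mu(a,b)\,\eta$ for some row $\xi$, column $\eta$ and monoid homomorphism $\mu\colon(\Theta\times\Theta)^*\to M_d(\Q)$. The characteristic function of a regular language is a rational series, as one sees from a deterministic automaton (see \cite{BR}). For each $l$, we write $\phi_l$ for the matrix $(\phi(a,b))_{a,b\in\Theta^l}$.

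\begin{proposition}\label{prop:series}
Let finitely many rational series on $\Theta\times\Theta$ be given. There are positive integers $m$ and $s$ such that, for every $k\ge1$, there exist a subgroup $L\le K$ and a {\rm(}non-unital\/{\rm)} algebra embedding
\[
\psi\colon\prod_{n=0}^\infty M_{\Theta^{k+n}}(\Q)\longrightarrow\U(L)
\]
with the following properties:
\begin{enumerate}
\item[(a)] $\psi$ sends each diagonal matrix unit of the $n$-th factor to a projection of rank $2^{-(mn+c)}$, where $c:=m+2sk$. It sends a sequence of matrices to the orthogonal direct sum of the images of its terms, extended by zero.
\item[(b)] $\psi\bigl((\phi_{k+n})_n\bigr)\in\Rat(L)$ for each of the given series $\phi$. This remains true if we replace by zero all the rows whose index does not begin with a word from a given subset of $\Theta^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The two-dimensional representation of $D_8$ is rational and orthogonal, so $\Q D_8$ contains $2\times2$ matrix units whose diagonal members are projections of rank $1/4$. Choose $s\ge4$ with $2^s>|\Theta|$, and an admissible triple with $\Phi\cong D_8^s$. Then $\Q\Phi$ contains $2^s\times2^s$ matrix units whose diagonal members are projections of rank $4^{-s}$. We take from them the $3\times3$ system used in Section \ref{sect:alphabet}. In the data factor, we take from them a system $f_{xy}$ indexed by $\Theta\sqcup\{\$\}$, where $\$$ is a new symbol.

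By forming direct sums, we may assume that all the given series have the same $\mu$ and $\eta$. Apply Theorem \ref{thm:fixed} with
\[
M:=\sum_{x,y\in\Theta}\mu(x,y)f_{xy},\qquad V:=\eta f_{\$\$}
\]
to obtain $r$ and $X$. Now $P$ is a projection of rank $\tau=4^{-3rs}$, and we define $m$ by $2^{-m}=4^{-s}\tau$. For words $a=a_0\cdots a_{n-1}$ and $b=b_0\cdots b_{n-1}$ in $\Theta$, set
\[
g_{ab}:=P_{n+1}\,f_{a_0b_0}\,\delta(f_{a_1b_1})\cdots\delta^{n-1}(f_{a_{n-1}b_{n-1}})\,\delta^n(f_{\$\$})\in\Q L_r .
\]
The factors lie in the group algebras of finite subgroups which generate their direct product. Hence, for each $n$, the $g_{ab}$ are matrix units, and the $g_{aa}$ are projections of rank $2^{-m(n+1)}$. The systems for different $n$ are orthogonal, because of the position of $\$$. Iterating the equation for $X$, we find that the entries of
\begin{equation}\label{eq:expansion}
X-\sum_{n<q}\ \sum_{a,b\in\Theta^n}\mu(a,b)\,\eta\,g_{ab}
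\end{equation}
lie in $P_q\,\U(L_r)$, for every $q\ge1$.

Given $k$, let $L:=\Phi^k\times L_r$, which embeds in $K$. For $u,v\in\Theta^k$, let $f_{uv}\in\Q[\Phi^k]$ be the tensor product of the $f_{u_jv_j}$. For $a,b\in\Theta^n$, let $\psi$ send the matrix unit indexed by $(ua,vb)$ to $f_{uv}\otimes g_{ab}$, and extend $\psi$ to sequences by taking orthogonal direct sums of operators. Then (a) holds.

If $\phi=\xi\mu\eta$ is one of the given series, consider
\[
Y:=\sum_{u,v\in\Theta^k}f_{uv}\otimes\xi\,\mu(u,v)\,X\in\Rat(L).
\]
By \eqref{eq:expansion}, $Y$ differs from the sum of the first $q$ blocks of $\psi((\phi_{k+n})_n)$ by an element of rank at most $\tau^q$. The rank of the sum of the remaining blocks also tends to $0$ as $q\to\infty$. Therefore $Y=\psi((\phi_{k+n})_n)$, by (R1). For the last statement, restrict $u$ to the given subset in the definition of $Y$.
\end{proof}

We say that a real number $x\ge0$ is \emph{computable in sublinear space} if it has an expansion $x=x_0+\sum_{j\ge1}x_j2^{-j}$, with $x_0\in\Z^+$ and $x_j\in\{0,1\}$ for $j\ge1$, such that some Turing machine, given $j$ in binary, computes $x_j$ using $o(j)$ cells.

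\begin{theorem}\label{thm:digits}
Let $K$ be a finitely generated group which contains copies of $K\times K$ and $D_8$. Then $\B(K)$ contains every nonnegative real number which is computable in sublinear space. In particular, so does $\B(\Grig)$.
\end{theorem}

\begin{proof}
Let $x$ be such a number. For positive integers $m$, $c$, $n$, put
\[
d_n(m,c):=\sum_{j=0}^{m-1}2^jx_{mn+c-j}\in\{0,\dots,2^m-1\},
\]
so that
\begin{equation}\label{eq:tail}
\sum_{n\ge1}d_n(m,c)\,2^{-(mn+c)}=\sum_{j>c}x_j2^{-j}.
\end{equation}
The values of $m$ and $c$ provided by Proposition \ref{prop:series} will depend on the machine that we are about to describe. For this reason, we pass them to the machine as part of its input.

We use a deterministic Turing machine working on a finite tape. Its input consists of a \emph{header} followed by $n\ge1$ further cells, which are blank except for an end marker on the last one. The header consists of a start marker, three integers $m,c,t$ written in binary (leading zeros are allowed), and a delimiter which occurs nowhere else. The machine starts on the first cell, and it keeps the header unchanged on a separate track. It counts the $n$ cells, tries to compute $d_n(m,c)$, and halts. It \emph{rejects} if it runs out of room or if $t\ge d_n(m,c)$, and it accepts otherwise. For a fixed header, the computation needs $o(n)$ cells, so the machine runs out of room for only finitely many $n$.

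Write configurations as words over a finite alphabet $\Theta$, with one letter for each cell and with the state recorded in the scanned cell. The following three languages over $\Theta\times\Theta$ are regular: the pairs $(b,a)$ such that $a$ is a configuration and $b$ is its successor; the pairs $(a,a)$ with $a$ an initial configuration; and the pairs $(a,a)$ with $a$ a rejecting configuration. Apply Proposition \ref{prop:series} to their characteristic functions, obtaining $m$ and $s$. Choose $k$ so large that, with $c=m+2sk$, each triple $(m,c,t)$ with $0\le t<2^m$ can be written as a header of length $k$. This is possible because $c$ has only $O(\log k)$ digits. Fix one such header for each $t$.

By Proposition \ref{prop:series}(b), $\Rat(L)$ contains elements
\[
W=\psi((W_n)),\qquad I=\psi((I_n)),\qquad R=\psi((R_n)),
\]
where $W_n$ is the matrix of the successor map on words of length $k+n$, where $I_n$ is the coordinate projection onto the initial configurations having one of the chosen headers, and where $R_n$ is the coordinate projection onto the rejecting configurations. All the powers of $W_n$ have entries in $\{0,1\}$, so $1-\frac12W_n$ is invertible, with inverse $\sum_{j\ge0}2^{-j}W_n^j$. We apply \eqref{eq:blocks} to the identities of the blocks together with the complement of their sum, on which $W$, $I$ and $R$ vanish. This shows that $1-\frac12W$ is invertible. Hence
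\[
Y:=\begin{pmatrix}R\,(1-\frac12W)^{-1}I\\[2pt] 1-I\end{pmatrix}
\]
is a matrix over $\Rat(L)$.

If $a$ is an initial configuration, then $R_n(1-\frac12W_n)^{-1}a=\sum_j2^{-j}R_nW_n^ja$ is nonzero exactly when the machine rejects $a$. Configurations with different headers give vectors with disjoint supports. Thus the kernel of the $n$-th block of $Y$ is spanned by the accepted initial configurations with a chosen header. Let $d'_n$ be their number. Then $d'_0=0$, and for $n\ge1$ we have $d'_n\le d_n(m,c)$, with equality for all but finitely many $n$. By \eqref{eq:blocks} and \eqref{eq:cramer},
\[
\nul Y=\sum_{n\ge1}d'_n\,2^{-(mn+c)}\in\B(K).
\]
In view of \eqref{eq:tail}, $x-\nul Y$ is a nonnegative dyadic rational.

Finally, $\B(K)$ is closed under addition. It contains $2^{-j}$ for every $j$, since this is the nullity of $1-h$, where $h$ is the averaging idempotent of a subgroup $\Z_2^j\le K$. Therefore $x\in\B(K)$. The statement about $\Grig$ follows from Lemma \ref{lem:branch}.
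\end{proof}

\begin{example}
The $j$-th binary digit of a fixed real algebraic number can be computed in space $O(\log j)$ \cite{DP}, and the same is true of $\pi$ (\cite{Yap}; see also \cite{DP}). Hence $\B(\Grig)$ contains $\pi$ and all nonnegative real algebraic numbers. For instance, some finite complex has a normal covering with deck group $\Grig$, and thus of subexponential growth, one of whose $L^2$-Betti numbers is $\sqrt2$.
\end{example}

We used noncommutativity of $\Phi$ to store the vertices of a program, and we used a single endomorphism $\delta$ at all levels of the tree. We do not know whether either is necessary.

\begin{question}
Does $\B(G)$ contain an irrational number for every finitely generated branch group $G$ with arbitrarily large finite subgroups? Does it for every finitely generated group $G$ which has a nontrivial element of finite order and contains a copy of $G\times G$?
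\end{question}

\end{document}
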